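\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathsf P}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}

\begin{document}
\title{\bf Backward uniqueness for fractional Fokker--Planck equations and the Osgood condition}
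\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\hrulefill

\noindent{\bf Abstract} We determine how regular an incompressible drift must be for backward uniqueness to hold for $\partial_t\theta+\dv(b\theta)+(-\Delta)^{\alpha/2}\theta=0$ on the torus $\T^d$, where $d\geq2$ and $\alpha\in(0,2)$. It holds for all drifts with spatial modulus of continuity $\omega$ if and only if $\int_0^1dr/\omega(r)=\infty$. If the integral converges, then every initial datum can be made exactly constant, in any prescribed time, by a drift which has modulus $\omega$ up to a constant factor and is H\"older continuous of every order below one. This is impossible for $\alpha=2$ with any bounded drift. In particular, a strongly well-posed SDE driven by an $\alpha$-stable process can reach its equilibrium exactly at a finite time. We also show that drifts bounded in $\C^l$, for any given $l$, can produce double exponential decay, and that this rate is optimal.

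\noindent\hrulefill

\section{Introduction}\label{sec1}
Let $\M$ be $\R^d$ or the torus $\T^d$, and let $T>0$. This paper concerns the fractional Fokker--Planck equation
\begin{equation}\label{FP}
\partial_t\theta+\dv(b\theta)+\Lambda^\alpha\theta=0,\quad (t,x)\in(0,T)\times\M,
\end{equation}
with $\Lambda^\alpha=(-\Delta)^{\alpha/2}$ and a bounded drift $b=b(t,x)$. It governs the law of the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
X_t=X_0+\int_0^tb(s,X_s)\,ds+L_t,
\end{equation}
in which $L$ is the rotationally invariant $\alpha$-stable process with generator $-\Lambda^\alpha$. For $\dv b=0$ it also describes a passive scalar in an incompressible flow. The backward uniqueness problem asks for which drifts $\theta(T)=0$ forces $\theta\equiv0$. For incompressible flows on $\T^d$, it asks whether stirring can make a scalar exactly uniform in finite time.

When $\alpha=2$, boundedness of $b$ is enough for backward uniqueness. This goes back to Lions and Malgrange \cite{LM} and to Bardos and Tartar \cite{BT}. Poon \cite{Poon} and Miles and Doering \cite{MD} showed that the decay is at most double exponential. The classical counterexamples of Pli\'s \cite{Plis} and Miller \cite{Miller} use rough \emph{second order} coefficients. For the role of the Osgood condition in the time variable for such coefficients, see Del Santo and Prizzi \cite{DP} and Del Santo, J\"ah and Paicu \cite{DJP}.

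Still for $\alpha=2$, complete dissipation at a fixed diffusivity was obtained by Hofmanov\'a, Pappalettera, Zhu and Zhu \cite{HPZZ} and by Rowan \cite{Row24}, with velocities outside $L^1_tL^\infty_x$. With H\"older velocities, Hess-Childs and Rowan \cite{HR} obtained it in the limit of vanishing diffusivity. Liss, Luan and Tan \cite{LLT} proved that, in this limit, anomalous dissipation occurs for every non-Osgood modulus. The work closest to ours is by Rowan \cite{Row25}. He constructed solutions that decay double exponentially for a bounded velocity on $\T^2$, like $e^{-ct^2}$ for a Lipschitz velocity on $\T^3$, and superexponentially for a smooth velocity on $\T^4$. He asked whether a uniformly smooth flow on $\T^2$ can produce double exponential decay.

When $\alpha\in(0,2)$, the forward problem is well understood for $\beta$-H\"older drifts. Silvestre \cite{Sil} proved differentiability of solutions of the drift-diffusion equation in the range $\alpha\leq1$, $\beta>1-\alpha$. Strong well-posedness of \eqref{SDE} for $\beta>1-\alpha/2$ is due to Priola \cite{Priola} and to Chen, Song and Zhang \cite{CSZ}. Tian and Wei \cite{TW} extended it to drifts that are only integrable in time.

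Much less is known about the backward problem for $\alpha<2$. The argument of \cite{LM,BT,Poon} needs $\|b\cdot\nabla\theta\|_{L^2}$ to be controlled by $\|\theta\|_{H^{\alpha/2}}$, and this fails for every $\alpha<2$. Logarithmic convexity remains available when the velocity is regular; see Constantin, Tarfulea and Vicol \cite{CTV} for the critical SQG equation. For H\"older drifts we know of neither a proof nor a counterexample, for any $\alpha<2$.

Here we solve this problem on $\T^d$, $d\geq2$, for all $\alpha\in(0,2)$. The positive result follows from a differential inequality for the fraction of the energy carried by low frequencies. For the negative result we follow Rowan's plan \cite{Row25} of moving the solution from one Fourier mode to a higher one, and then removing the remaining error exactly. As in \cite{Plis,Miller}, each new mode is introduced while it is negligible and later overtakes the old one. The new ingredient is Theorem \ref{transfer}, which achieves this transfer with an almost Lipschitz shear at the fastest possible rate.

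\subsection{Setup and notations}
The following conventions are used below.

$\bullet$ $\T=\R/2\pi\Z$ carries the normalized Lebesgue measure, and functions on $\T^d$ are viewed as periodic functions on $\R^d$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$. The $\C^j$ norm is the largest supremum norm of a derivative of order at most $j$. We put $D=-\ii\nabla$ and $S_t=e^{-t\Lambda^\alpha}$.

$\bullet$ A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ that vanishes only at $0$. It is \emph{Osgood} if $\int_0^1dr/\omega(r)=\infty$. Put $\Omega(K)=K\omega(1/K)$. Then $\Omega$ is nondecreasing, $\Omega(2K)\leq2\Omega(K)$, and
\begin{equation}\label{mod}
\Omega(K)\min\{r,1/K\}\leq\omega(r)\leq(1+Kr)\,\omega(1/K).
\end{equation}
For each $\nu>0$, a change of variables gives
\begin{equation}\label{osg}
\int_1^\infty\frac{dK}{K\,\Omega(K^\nu)}=\frac1\nu\int_0^1\frac{dr}{\omega(r)}.
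\end{equation}

$\bullet$ $L^\infty([0,T];\C^\omega)$ consists of the bounded Borel vector fields with $|b(t,x)-b(t,y)|\leq C\omega(|x-y|)$ for all $t,x,y$. The least such $C$ is denoted by $[b]_\omega$. For $\omega(r)=r^\beta$ with $\beta\in(0,1)$ we write $\C^\beta$.

$\bullet$ A \emph{solution} of \eqref{FP} is a real distributional solution in $L^\infty(0,T;L^2)\cap L^2(0,T;H^{\alpha/2})$. We always take its weakly continuous representative. For all drifts in our theorems, each $L^2$ datum has exactly one solution; see the comment after Lemma \ref{flux}.

$\bullet$ A vector $p\in\Z^d$ is \emph{primitive} if its entries have greatest common divisor one. Unnumbered constants $C,c>0$ may change from one occurrence to the next.

\subsection{Main results}
We begin with a heuristic comparison of the forward and backward problems.

$\bullet$ The equation is invariant under $b\mapsto\vartheta^{1-1/\alpha}b(\vartheta t,\vartheta^{1/\alpha}x)$, which multiplies the $\C^\beta$ seminorm by $\vartheta^{(\alpha+\beta-1)/\alpha}$. Thus $\C^\beta$ is subcritical for $\beta>1-\alpha$, and the forward threshold improves as $\alpha$ grows.

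$\bullet$ A solution can vanish only if its frequency $K$ becomes infinite in finite time. A shear of wavelength $1/k$ and modulus $\omega$ changes $K$ at the relative rate $\Omega(k)$. The damping rates at frequencies $K$ and $K+k$ differ by about $K^{\alpha-1}k$. This difference stays negligible during a transfer as long as $k\ll K^{1-\alpha/2}$. For $\alpha=2$ there is no such range. For $\alpha<2$ one may take $k=K^\gamma$ with a small $\gamma>0$, which suggests the law $\dot K\approx K\Omega(K^\gamma)$. By \eqref{osg}, this blows up exactly when $\omega$ is not Osgood, whatever the value of $\alpha$.

The next two theorems confirm this prediction.

\begin{theorem}\label{th1}
Let $d\geq1$, $\alpha\in(0,2)$, and $\M=\R^d$ or $\T^d$.

(i) Let $\omega$ be Osgood and $b\in L^\infty([0,T];\C^\omega)$. Assume either that $\dv b=0$, or that $b\in L^\infty([0,T];\C^\beta)$ for some $\beta\in(1-\alpha/2,1)$. Then every solution of \eqref{FP} with $\theta(T)=0$ vanishes identically.

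(ii) If $b\in L^\infty([0,\infty);W^{1,\infty})$ and $\theta(0)\neq0$, then $\|\theta(t)\|\geq\exp(-Ce^{Ct})$ for all $t\geq0$, where $C$ depends on $d,\alpha,b$ and $\theta(0)$.
\end{theorem}

Both statements are sharp.

\begin{theorem}\label{th2}
Let $d\geq2$, $\alpha\in(0,2)$ and $\M=\T^d$. In (i) and (ii), let $T>0$ and let $\omega$ be any modulus that is not Osgood.

(i) For every $\theta_0\in L^2(\T^d)$ there is a divergence-free drift
\begin{equation}\label{class}
b\in L^\infty([0,T];\C^\omega)\cap\bigcap_{\beta<1}L^\infty([0,T];\C^\beta)
\end{equation}
such that the solution with datum $\theta_0$ satisfies $\theta(T)\equiv\int_{\T^d}\theta_0$.

(ii) For $\theta_0=\cos(p\cdot x)$ with a suitable $p\neq0$, one can in addition arrange that $[b]_\omega\leq1$.

(iii) For every $l\in\N$ and $\theta_0\in L^2(\T^d)$ there is a divergence-free $b\in L^\infty([0,\infty);\C^l)$ such that
\[
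\Big\|\theta(t)-\int_{\T^d}\theta_0\Big\|\leq C\exp(-e^{ct}),\quad t\geq0,
\]
with constants $C,c>0$.
\end{theorem}

\begin{remark}\label{rem}
(i) On $\T^d$ with $d\geq2$, backward uniqueness therefore holds for all divergence-free drifts in $L^\infty([0,T];\C^\omega)$ if and only if $\omega$ is Osgood. If $\omega(r)=r\log^a(1/r)$ near $0$, the condition reads $a\leq1$.

(ii) Applying Theorem \ref{th2} (i) on consecutive time intervals gives one drift that makes any finite family of data constant.

(iii) Theorem \ref{th2} (iii) answers the fractional version of the question in \cite{Row25}, for each finite order of smoothness. It says nothing about the case $\alpha=2$.
\end{remark}

For $b\in L^\infty([0,T];\C^\beta)$ with $\beta>1-\alpha/2$, equation \eqref{SDE} has a weak solution, which is unique in law and pathwise unique; see \cite[Theorem 1.1]{TW}. We obtain the following consequence.

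\begin{corollary}\label{cor}
(i) If such a drift also belongs to $L^\infty([0,T];\C^\omega)$ with $\omega$ Osgood, then the law of $X_T$ determines the law of $X_0$.

(ii) Let $d\geq2$ and let $\omega$ be a modulus that is not Osgood. For every initial law on $\T^d$, Dirac masses included, there is a divergence-free drift satisfying \eqref{class} for which $X_T$ is uniformly distributed on $\T^d$.
\end{corollary}

\section{Fractional Fokker--Planck equations}\label{sec2}
This section contains four results on \eqref{FP}. The first is the basis of Theorem \ref{th1}, and the other three are the building blocks of Theorem \ref{th2}.

Fix a smooth radial function $\chi$, nonincreasing in $|\xi|$, with $\chi=1$ for $|\xi|\leq1$ and $\chi=0$ for $|\xi|\geq2$. The operator $\chi(D/K)$ is the convolution with an even Schwartz function $\kappa_K(h)=K^d\kappa(Kh)$. For a solution $\theta$, put
\[
E=\|\theta\|^2,\quad \D=\|\Lambda^{\alpha/2}\theta\|^2,\quad
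E_K=\langle\chi(D/K)\theta,\theta\rangle,\quad \D_K=\langle\chi(D/K)\Lambda^\alpha\theta,\theta\rangle.
\]
The flux estimates below are in the spirit of \cite{CET}.

\begin{lemma}\label{flux}
Let $b\in L^\infty([0,T];\C^\omega)$. Assume either that $\omega$ is Osgood and $\dv b=0$, or that $b\in L^\infty([0,T];\C^\beta)$ with $\beta\in(1-\alpha/2,1)$. Then $E$ and $E_K$ are absolutely continuous. For $K\geq1$,
\begin{align}
E_K'&=-2\D_K+\Pi_K, & |\Pi_K|&\leq C\Omega(K)E,\label{EK}\\
E'&=-2\D+\Pi, & |\Pi|&\leq C\Omega(K^\nu)E+K^{-\alpha}\D.\label{E}
\end{align}
The constants $\nu\geq1$ and $C$ depend only on $d,\alpha,\beta,\omega$ and the seminorms of $b$. If $\dv b=0$, then $\Pi=0$.
\end{lemma}

\begin{proof}
Write $\delta_hf(x)=f(x)-f(x-h)$, so that $\|\delta_h\theta\|^2\leq4|h|^\alpha\D$. The map $t\mapsto\theta(t)$ is Lipschitz with values in $H^{-2}$. Hence $E_K$ is Lipschitz, and the identity in \eqref{EK} holds with
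\[
\Pi_K=2\langle b\theta,\nabla\kappa_K*\theta\rangle
=\int_\M\int_{\R^d}\nabla\kappa_K(h)\cdot\delta_hb(x)\,\theta(x)\theta(x-h)\,dh\,dx.
\]
The bound in \eqref{EK} follows from \eqref{mod}.

Suppose that $\dv b=0$. Then $\int\nabla\kappa_K(h)\cdot\delta_hb(x)\,dh=0$. By symmetry, $\theta(x)\theta(x-h)$ may therefore be replaced by $-\frac12(\delta_h\theta(x))^2$, which gives $|\Pi_K|\leq C\Omega(K)K^{-\alpha}\D$. If $\omega$ is Osgood, then \eqref{osg} shows that $\Omega(K)K^{-\alpha}\to0$ along a sequence. In the H\"older case the same holds with $\omega(r)=r^\beta$. Integrating \eqref{EK} and passing to the limit, we obtain $E'=-2\D$.

Now suppose that $b\in L^\infty([0,T];\C^\beta)$, and let $\delta=\beta+\alpha/2-1>0$. For $L\geq1$ put $g=\kappa_{2L}-\kappa_L$ and $G=\dv(g*b)$. Then
\[
\Pi_{2L}-\Pi_L=-\iint\nabla g(h)\cdot\delta_hb(x)\,\theta(x)\,\delta_h\theta(x)\,dh\,dx-\int\theta^2G\,dx.
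\]
The first term is at most $CL^{-\delta}\sqrt{E\D}$ in absolute value. Moreover $\|G\|_\infty\leq CL^{1-\beta}$ and $\kappa_{L/2}*G=0$. So the second term is bounded by
\[
CL^{1-\beta}\|\theta^2-\kappa_{L/2}*\theta^2\|_{L^1}\leq CL^{-\delta}\sqrt{E\D}.
\]
Summing over dyadic multiples of $L$, we find that $E'=-2\D+\Pi$ with $|\Pi-\Pi_L|\leq CL^{-\delta}\sqrt{E\D}$. Take $\nu=\max\{1,\alpha/\delta\}$ and $L=K^\nu$. Young's inequality and $\Omega(K^\nu)\geq\omega(1)$ give \eqref{E}.
\end{proof}

With $K=1$, \eqref{E} yields
\begin{equation}\label{energy}
E'+\D\leq CE.
\end{equation}
Thus solutions are unique and continuous in $L^2$. They exist for every $L^2$ datum, as one sees by mollifying $b$.

In the rest of this section $\M=\T^d$ with $d\geq2$, and all drifts are divergence-free and Lipschitz in space. For any sufficiently regular $\tilde\theta$, the energy estimate gives
\begin{equation}\label{contr}
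\|\theta(t)-\tilde\theta(t)\|\leq\|\theta(0)-\tilde\theta(0)\|+\int_0^t\|(\partial_s+b\cdot\nabla+\Lambda^\alpha)\tilde\theta\|\,ds.
\end{equation}
We first bring an arbitrary datum close to a single Fourier mode. The approximation of rearrangements by flows used here is classical; see \cite{BG}.

\begin{lemma}\label{start}
Let $\theta_0\in L^2(\T^d)$ be nonzero with mean zero, and let $T_0,A>0$. For all large $K$ and all $p\in\Z^d$ with $|p|\geq K$, there are $c>0$ and a divergence-free drift $b$, bounded in every $\C^l$, such that
\[
\|\theta(T_0)-c\cos(p\cdot x)\|\leq cK^{-A}.
\]
\end{lemma}

\begin{proof}
Let $f\in L^2(\T)$ be even, nonincreasing on $[0,\pi]$ and equimeasurable with $\theta_0$. Then $c_1=2\int_\T f\cos>0$, and $F=f(p\cdot x)$ is also equimeasurable with $\theta_0$. For $t\in[T_0/2,T_0]$ and large $K$,
\[
\|S_tF-c_1e^{-t|p|^\alpha}\cos(p\cdot x)\|\leq\|f\|e^{-t(2|p|)^\alpha}\leq\tfrac12K^{-A}c_1e^{-t|p|^\alpha}.
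\]
It is thus enough to bring $\theta$ arbitrarily close to $F$ within time $T_0/2$, and then to switch the drift off.

We first do this without diffusion. Replace $\theta_0$ and $F$ by their averages over a fine grid of cubes. Monotone rearrangement is a contraction in $L^2$. Hence a permutation of the cubes takes the first averaged function as close to the second as we wish. This permutation is a product of exchanges of neighbouring cubes.

Choose coordinates in which two such cubes form $[-2,2]\times[-1,1]^{d-1}$, and let $\varrho=((x_1/2)^{2q}+x_2^{2q})^{1/q}$ with $q\in\N$. By homogeneity, all nontrivial orbits of $(-\partial_2\varrho,\partial_1\varrho,0,\dots,0)$ have the same period. After half a period the flow maps $(x_1,x_2)$ to $(-x_1,-x_2)$. Multiply this field by cut-offs that depend only on $\varrho$ and $x_3,\dots,x_d$, and take $q$ large. The resulting smooth incompressible flow exchanges the two cubes, up to a set of arbitrarily small measure, and fixes the other cubes.

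We obtain a smooth divergence-free field $v(s,x)$, $0\leq s\leq1$, and a smooth solution $\vartheta$ of $\partial_s\vartheta+v\cdot\nabla\vartheta=0$ with $\vartheta(0)$ close to $\theta_0$ and $\vartheta(1)$ close to $F$. For the drift $t_0^{-1}v(t/t_0,x)$, \eqref{contr} gives
\[
\|\theta(t_0)-\vartheta(1)\|\leq\|\theta_0-\vartheta(0)\|+t_0\sup_s\|\Lambda^\alpha\vartheta(s)\|.
\]
It remains to take $t_0$ small.
\end{proof}

The next lemma turns an approximate mode into an exact plane wave. The idea of removing the error on a sequence of dyadic time intervals comes from \cite{Row25}, where a linear control problem is solved along one line of frequencies. We use a pointwise inversion instead, which treats all directions at once.

\begin{lemma}\label{flat}
For $l\in\N$ there are $A,K_0\geq1$, depending only on $d,\alpha,l$, with the following property. Let $K\geq K_0$, let $p\in\Z^d$ be primitive with $|p|\leq2K$, and suppose that
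\[
\|\theta_0-\cos(p\cdot x+\phi)\|\leq K^{-A}
\]
for some $\phi\in\R$. Then there are $t_*\leq4K^{-3}$ and a divergence-free drift with $\|b(t)\|_{\C^l}\leq1/K$ such that $\theta(t_*)$ is a function of $p\cdot x$ and $\|\theta(t_*)-\cos(p\cdot x+\phi)\|\leq1/4$.
\end{lemma}

\begin{proof}
After a translation, $\phi=0$. Let $\PP$ be the projection onto the frequencies in $\Z p$. Put $j=l+d+2$ and $J=2j+5$.

\smallskip
{\bf Step 1: one correction.} Suppose that the state is $F+u$, where
\begin{equation}\label{state}
F=f(p\cdot x),\quad \|f-\cos\|_{\C^{j+1}}\leq\tfrac18,\quad \PP u=0,\quad \|u\|_{\C^j}\leq a.
\end{equation}
Let $0<\eta\leq1/K$ and $0<h\leq1$. With $f'$ evaluated at $p\cdot x$, define
\[
g=\frac{uf'}{f'^2+\eta^2},\qquad z(t)=u\Big(1-\frac th\,\frac{f'^2}{f'^2+\eta^2}\Big),\quad 0\leq t\leq h.
\]
Then $\PP g=0$, $\|g\|_{\C^j}\leq Ca\eta^{-2j-1}$ and $\|z(t)\|_{\C^2}\leq Ca\eta^{-4}$.

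For $\xi\in\Z^d\setminus\Z p$ let $p_\xi=p-(p\cdot\xi)\xi/|\xi|^2$. Since $p$ is primitive, $\xi$ is not parallel to $p$, and so $|p_\xi|\geq1/|\xi|$. Define a real vector field $v$ by $\hat v(\xi)=\hat g(\xi)p_\xi/|p_\xi|^2$ for these $\xi$, and $\hat v=0$ on $\Z p$. It satisfies
\[
\dv v=0,\qquad v\cdot p=g,\qquad \|v\|_{\C^l}\leq Ca\eta^{-2j-1}.
\]
Use the drift $b=v/h$ for time $h$. We have $\partial_tz+b\cdot\nabla F=0$, and hence
\[
(\partial_t+b\cdot\nabla+\Lambda^\alpha)(S_tF+z)=\Lambda^\alpha z+b\cdot\nabla(S_tF-F)+b\cdot\nabla z.
\]
Here $\|\nabla(S_tF-F)\|\leq CtK^3$. Also, \eqref{state} implies that $\{|f'|\leq r\}$ has measure at most $Cr$, so that $\|z(h)\|\leq Ca\eta^{1/2}$. By \eqref{contr}, the state after time $h$ is $S_hF+r$ with
\begin{equation}\label{kick}
\|r\|\leq Ca\big(\eta^{1/2}+\eta^{-J}(h+a)\big).
\end{equation}

{\bf Step 2: iteration.} Fix $B\geq1$ such that $\sum_{\xi\in\Z^d}(1+|\xi|)^{j+1}e^{-\delta|\xi|^\alpha}\leq\delta^{-B}$ for all small $\delta>0$. For $i\geq0$ set
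\[
\delta_i=2^{-i}K^{-3},\quad \eta_i=\delta_i^{2B+2},\quad h_i=\delta_i^{B+1}\eta_i^J,\quad a_i=h_i^2,\quad e_i=\delta_i^Ba_i.
\]
Thus $e_i=\delta_i^{A_0}$ for a fixed $A_0$, and we take $A=3A_0$.

Suppose that stage $i$ starts from $F_i+r_i$, where $F_i$ is a function of $p\cdot x$ and $\|r_i\|\leq e_i$. This holds for $i=0$ with $F_0=\cos(p\cdot x)$. Use the zero drift for time $\delta_i$. The state becomes $F+u$, where
\[
F=S_{\delta_i}F_i+\PP S_{\delta_i}r_i,\qquad u=(1-\PP)S_{\delta_i}r_i.
\]
By the choice of $B$, $\|u\|_{\C^j}\leq a_i$. For the same reason, the profile of $\PP S_{\delta_i}r_i$ has $\C^{j+1}(\T)$ norm at most $a_i$. Now apply Step 1 with $\eta_i,h_i,a_i$, and put $F_{i+1}=S_{h_i}F$. For large $K$, \eqref{kick} gives
\[
\|r_{i+1}\|\leq C\delta_ie_i\leq e_{i+1},\qquad\text{and}\qquad \|b\|_{\C^l}\leq C\delta_i^{B+1}\leq1/K.
\]

The total time is $t_*=\sum_i(\delta_i+h_i)\leq4K^{-3}$. The semigroup acts on profiles as a contraction of $\C^{j+1}(\T)$. All profiles therefore stay within $t_*|p|^\alpha+\sum_ia_i\leq C/K$ of $\cos$ in this norm, which justifies \eqref{state} at every stage. Since $r_i\to0$ and $\theta$ is continuous in $L^2$, the lemma follows.
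\end{proof}

We come to the main step. For a shear $b=(V(t,x_2)/K,0,\dots,0)$ with $K\in\N$, the function $\RE(e^{\ii Kx_1+\ii\phi}w(t,x_2))$ solves \eqref{FP} whenever
\begin{equation}\label{1D}
\partial_tw+\sigma(D)w+\ii Vw=0,\quad y\in\T,\qquad \sigma(\xi)=(K^2+\xi^2)^{\alpha/2}.
\end{equation}
Let $\gamma=(2-\alpha)/4$. Consider an integer $k$ and a real number $\mu$ with
\begin{equation}\label{par}
1\leq k\leq K^\gamma,\quad 1\leq\mu\leq(\log K)^2,\qquad\text{and put}\quad
\tau=\Big(\frac{\log K}{\mu K^\alpha}\Big)^{1/2},\quad R=K\mu\tau.
\end{equation}

\begin{theorem}\label{transfer}
For $l\in\N$ and $A>0$ there are $H\geq A$, $C_0$ and $K_0$, depending only on $\alpha,l,A$, with the following property. Let $K\geq K_0$, let \eqref{par} hold, and let $n,n'$ be integers with $K/2\leq n\leq K$ and $n\leq n'\leq n+R$. Then there is a smooth real function $V$ on $[0,\tau]\times\T$ with
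\begin{equation}\label{Vbound}
\|\partial_y^jV\|_\infty\leq C_0K\mu k^{j-1},\quad 0\leq j\leq l,
\end{equation}
such that the solution of \eqref{1D} with $w(0)=e^{\ii ny}$ satisfies
\begin{equation}\label{goal}
\|w(\tau)-c_*e^{-\ii n'y}\|\leq K^{-A}c_*,\qquad c_*=K^He^{-\sigma(n')\tau}.
\end{equation}
\end{theorem}

The potential has two parts. A slowly varying part $V_0$ multiplies the wave $e^{\ii ny}$ by a factor $K^{H\psi(t,y)}$ and divides the wave $e^{-\ii n'y}$ by the same factor. A very small oscillating part $V_1$ creates the second wave from the first in the region $\psi\geq1$, which travels around the circle. When $\psi$ has returned to zero, the second wave is ahead by a large power of $K$.

\begin{proof}
Throughout, $K$ is large and all estimates are uniform in $n,n',k,\mu$.

\smallskip
{\bf Step 1: sizes and profiles.} By \eqref{par},
\begin{equation}\label{sizes}
K^{\alpha-1}R\tau=\log K,\qquad \tau=K^{-\alpha/2+o(1)},\qquad R=K^{2\gamma+o(1)}.
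\end{equation}
Let $\eps=K^{-\min\{\gamma,\alpha/2\}/2}$. Each of $k/R$, $R/K$ and $(K^\alpha\tau)^{-1}$ is smaller than $\eps$ divided by any fixed power of $\log K$. We have $|\sigma^{(q)}(\xi)|\leq C_{\alpha,q}(K+|\xi|)^{\alpha-q}$, and $g:=\sigma'(n)$ is comparable to $K^{\alpha-1}$. Fix $C_1=C_1(\alpha)$ with $0\leq\sigma'\leq C_1K^{\alpha-1}$ on $[0,2K]$, and set
\[
H=A+C_1+l+2,\qquad L=H\log K.
\]

We use the variables $s=t/\tau\in[0,1]$ and $z=ky\in\T$. For a function of $(s,z)$, the notation $f=\OO(\rho)$ means that $f$ and each of its derivatives are bounded by a constant times $\rho$. The constant may depend on the order of the derivative, on $\alpha$ and $H$, and on two integers $J,P$ chosen below.

Take $\vartheta\in\C_c^\infty((0,1);[0,1])$ equal to $1$ on $[1/3,2/3]$, and put
\[
\Psi=2\vartheta(s)\sin(z-6\pi s),\qquad \psi=\partial_z\Psi.
\]
For every $z$ there is an $s$ with $\psi(s,z)=2$. Hence there is a fixed smooth function $\zeta$ with
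\[
\supp\zeta\subset\{\psi\geq1\},\qquad \int_0^1\zeta(s,z)\,ds=1\quad\text{for all }z.
\]
For example, normalize $f(\psi)$ for a smooth $f\geq0$ that is positive exactly on $(1,\infty)$. Define
\[
\Phi=-\frac{L}{g\tau k}\,\partial_s\Psi,\qquad V_0=-\partial_t\Phi,\qquad \varphi=\frac{\partial_y\Phi}{R}=-\frac{L}{g\tau R}\,\partial_s\psi.
\]
By \eqref{sizes}, $\varphi=\OO(1)$, $\Phi=\OO(R/k)$ and $V_0=\OO(K\mu/k)$, with constants that do not involve $J,P$. The only frequencies of $V_0$ in $y$ are $\pm k$.

Let $N=n+n'$ and $\xi_j=n-jN$ for $j\in\Z$. Then $\xi_0=n$, $\xi_1=-n'$, and $|\xi_j|\geq3n$ for $j\neq0,1$. Put
\[
G_1=e^{-\sigma(n')t+L-L\psi},\qquad G_j=e^{-\sigma(n)t+L\psi}\ \ (j\neq1),\qquad Q=G_1/G_0.
\]
All $G_j$ are at most $K^{3H}e^{-\sigma(n)t}$. On $\supp\zeta$ we have $Q\leq K^{-H}$, and the derivatives of $\log Q$ are $\OO(\log K)$. Therefore $\zeta Q$ and $\zeta Q^2$ are $\OO(\eps)$, and $\tau^{-1}\zeta Q=\OO(K^{1-H})$.

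\smallskip
{\bf Step 2: an approximate solution.} We look for a complex function $u(z)$ and finitely many nonzero amplitudes $a_j(s,z)$, and set
\[
h=\ii\tau^{-1}\zeta Qu,\qquad V_1=2\RE(he^{-\ii Ny}),\qquad W=\sum_je^{\ii\xi_jy+\ii\Phi}G_ja_j.
\]
For $P\geq2$, Plancherel's theorem gives
\begin{equation}\label{taylor}
\Big\|\sigma(\xi_j+D)f-\sum_{q<P}\frac{\sigma^{(q)}(\xi_j)}{q!}D^qf\Big\|\leq CK^{\alpha-P}\|\partial_y^Pf\|.
\end{equation}
We apply this to $f=e^{\ii\Phi}G_ja_j$. Conjugation by $e^{\ii\Phi}G_j$ turns $D$ into $R\varphi+kZ_j$, where $Z_j=-\ii(\partial_z+\partial_z\log G_j)$. Up to the remainders in \eqref{taylor}, we obtain
\[
\tau(\partial_t+\sigma(D)+\ii V_0+\ii V_1)W=\sum_je^{\ii\xi_jy+\ii\Phi}G_j\,\mathcal E_j,
\]
where
\begin{align*}
\mathcal E_j&=\partial_sa_j+\Gamma_ja_j+\mathcal R_ja_j-\frac{\zeta Q}{G_j}\big(uG_{j-1}a_{j-1}-\bar uG_{j+1}a_{j+1}\big),\\
\Gamma_j&=\tau\big(\partial_t\log G_j+\sigma(\xi_j)+\sigma'(\xi_j)R\varphi\big),\\
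\mathcal R_j&=\tau\sigma'(\xi_j)kZ_j+\tau\sum_{q=2}^{P-1}\frac{\sigma^{(q)}(\xi_j)}{q!}(R\varphi+kZ_j)^q.
\end{align*}
Only $|j|\leq J+2$ will occur. By \eqref{sizes},
\[
\tau K^{\alpha-1}k=(k/R)\log K,\qquad \tau K^{\alpha-q}R^q=(R/K)^{q-1}\log K.
\]
So $\mathcal R_j$ is a differential operator in $z$ with coefficients $\OO(\eps)$. Since $\tau R\varphi=-(L/g)\partial_s\psi$ and $\sigma'$ is odd, we have
\[
\Gamma_0=0,\qquad \Gamma_1=\Big(\frac{\sigma'(n')}g-1\Big)L\partial_s\psi=\OO(\eps).
\]
For $j\neq0,1$ we have $\Gamma_j=\lambda_j+\OO(\log K)$, where $\lambda_j=\tau(\sigma(\xi_j)-\sigma(n))$ lies between $cK^\alpha\tau$ and $K$. Consequently
\begin{equation}\label{system}
\begin{aligned}
\mathcal E_0&=\partial_sa_0+\eps\mathcal B_0,\\
\mathcal E_1&=\partial_sa_1-\zeta ua_0+\zeta\bar ua_2+\eps\mathcal B_1,\\
\mathcal E_j&=\lambda_j(a_j+\eps\mathcal B_j),\quad j\neq0,1.
\end{aligned}
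\end{equation}
Here $\mathcal B_j$ is the sum of a linear differential operator in $(s,z)$ applied to $a_j$ and of multiples of $ua_{j-1}$ and $\bar ua_{j+1}$. All coefficients in $\mathcal B_j$ are $\OO(1)$, and those of the last two terms are supported in $\supp\zeta$.

Keep these coefficients fixed and treat the displayed $\eps$ in \eqref{system} as an expansion parameter. We substitute
\[
a_j=\sum_{r=0}^J\eps^ra_{j,r},\qquad u=\sum_{r=0}^J\eps^ru_r,
\]
and cancel the powers $\eps^0,\dots,\eps^J$. At order zero take
\[
a_{0,0}=1,\qquad u_0=1,\qquad a_{1,0}=\int_0^s\zeta(s',z)\,ds',\qquad a_{j,0}=0\ \ (j\neq0,1).
\]
At order $r\geq1$, the third line of \eqref{system} gives $a_{j,r}$ for $j\neq0,1$ in terms of lower orders. The first line gives $a_{0,r}$ by integration, with $a_{0,r}(0,z)=0$. Since $a_{2,0}=0$, the second line then reads $\partial_sa_{1,r}=\zeta u_r+f_r$ with a known function $f_r$. Choose
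\[
u_r(z)=-\int_0^1f_r(s,z)\,ds,\qquad a_{1,r}(0,z)=0.
\]
This ensures that $a_{1,r}(1,z)=0$.

By induction, all $a_{j,r}$ and $u_r$ are $\OO(1)$, and $a_{j,r}=0$ unless $-r\leq j\leq r+1$. For $j\neq0,1$ the function $a_{j,r}$ is supported in $\supp\zeta$. Since $\Phi$, $\psi$ and $\zeta$ vanish near $s=0$ and $s=1$, it follows that
\begin{equation}\label{ends}
W(0)=e^{\ii ny},\qquad W(\tau)=c_*e^{-\ii n'y}+e^{-\sigma(n)\tau}a_0(1,ky)e^{\ii ny},\qquad |a_0|\leq2.
\end{equation}
Moreover $\mathcal E_j=\OO(K\eps^{J+1})$, and the remainders in \eqref{taylor} are at most $CK^{\alpha+3H}(R/K)^Pe^{-\sigma(n)t}$. Given any $B>0$, we can therefore fix $J$ and $P$ so that
\begin{equation}\label{res}
\|(\partial_t+\sigma(D)+\ii V_0+\ii V_1)W\|\leq K^{-B}e^{-\sigma(n)t}.
\end{equation}

{\bf Step 3: stability.} Errors at low frequencies decay much more slowly than $W$, so \eqref{res} has to be combined with a weighted estimate.

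We have $h=\OO(K^{1-H})$. Let $h^\flat$ be the partial Fourier sum of $h$ in $z$ over the frequencies of size at most $1/\eps$. Then $h-h^\flat$ is smaller than every power of $1/K$. Define
\[
V=V_0+2\RE(h^\flat e^{-\ii Ny}).
\]
Since $H\geq l+2$, the second term has $\C^l$ norm at most $1$ in $y$, and the moduli of its Fourier coefficients sum to at most $1$. This proves \eqref{Vbound}. Every frequency $\eta$ of $V$ satisfies
\begin{equation}\label{spec}
\dist(\eta,N\Z)\leq k/\eps\leq R/\log K.
\end{equation}

Put
\[
\varpi(\xi)=\dist(\xi,n+N\Z),\qquad \rho(t)=C_1K^{\alpha-1}(\tau-t)\leq C_1R^{-1}\log K.
\]
All points of $n+N\Z$ have modulus at least $n$, so $\varpi(\xi)\geq n-|\xi|$. Hence
\begin{equation}\label{symbol}
\rho'(t)\varpi(\xi)-\sigma(\xi)\leq-\sigma(n)\quad\text{for all }\xi.
\end{equation}
Also $|\varpi(\xi+\eta)-\varpi(\xi)|\leq\dist(\eta,N\Z)$. By \eqref{spec}, the operator $e^{\rho\varpi(D)}Ve^{-\rho\varpi(D)}-V$ has norm on $L^2$ at most
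\[
\sum_\eta|\hat V(\eta)|\big(e^{\rho\dist(\eta,N\Z)}-1\big)\leq C\big(\rho k\|V_0\|_\infty+1\big)\leq\frac{C_2\log K}\tau,
\]
where $C_2$ depends only on $\alpha$ and $H$.

Let $v$ solve $(\partial_t+\sigma(D)+\ii V)v=f$ with $v(0)=0$. Because $V$ is real, the last bound and \eqref{symbol} show that $U=e^{\rho\varpi(D)}v$ satisfies
\[
\frac d{dt}\|U\|\leq\Big(-\sigma(n)+\frac{C_2\log K}\tau\Big)\|U\|+\|e^{\rho\varpi(D)}f\|.
\]
As $\rho(\tau)=0$, we conclude that
\begin{equation}\label{stab}
\|v(\tau)\|\leq K^{C_2}\int_0^\tau e^{-\sigma(n)(\tau-t)}\|e^{\rho(t)\varpi(D)}f(t)\|\,dt.
\end{equation}

{\bf Step 4: conclusion.} Fix $C_3\geq1+2\sup|\varphi|$, depending only on $\alpha$ and $H$. Choose $B=C_2+C_1(C_3+2)+1$ in \eqref{res}. This is legitimate, because $C_1,C_2,C_3$ do not depend on $J$ and $P$.

Let $\PP_r$ be the projection onto the frequencies with $\varpi(\xi)\leq r$. If $m\in\Z$ and $|m|k>C_3R$, then $|\partial_z\Phi|\leq|m|/2$, and all higher $z$-derivatives of $\Phi$ are $O(|m|)$. Repeated integration by parts bounds the $m$th Fourier coefficient of $e^{\ii\Phi}G_ja_j$ in $z$ by
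\[
C\big(|m|^{-1}\log K\big)^qK^{3H}e^{-\sigma(n)t}
\]
for each fixed $q$. Since $|m|\geq R/k$, we obtain, for every fixed $M$ and all large $K$,
\begin{equation}\label{tail}
\|(1-\PP_{C_3R})W(t)\|\leq K^{-M}e^{-\sigma(n)t}.
\end{equation}

Write $\PP=\PP_{(C_3+1)R}$ and $f=(\partial_t+\sigma(D)+\ii V)\PP W$. Then
\[
f=\PP(\partial_t+\sigma(D)+\ii V)W+\ii(1-\PP)VW-\ii V(1-\PP)W.
\]
By \eqref{spec}, $(1-\PP)V\PP_{C_3R}=0$. So \eqref{res}, \eqref{tail} and the bound on $h-h^\flat$ give $\|f\|\leq2K^{-B}e^{-\sigma(n)t}$. The frequencies of $f$ satisfy $\varpi\leq(C_3+2)R$, and there $e^{\rho\varpi}\leq K^{C_1(C_3+2)}$.

Apply \eqref{stab} to $v=\PP W-w$, which vanishes at $t=0$. This gives $\|v(\tau)\|\leq e^{-\sigma(n)\tau}$. Together with \eqref{ends} and \eqref{tail}, we get
\[
\|w(\tau)-c_*e^{-\ii n'y}\|\leq4e^{-\sigma(n)\tau}\leq4K^{C_1-H}c_*.
\]
In the last step we used $(\sigma(n')-\sigma(n))\tau\leq C_1K^{\alpha-1}R\tau=C_1\log K$. The choice of $H$ now yields \eqref{goal}.
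\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec3}
We show that the frequency below which half of the energy lies cannot become infinite in finite time.

\subsection{To prove Theorem \ref{th1} (i)}
Suppose that $\theta(t_0)\neq0$, and let $t_1\in(t_0,T]$ be the first zero of $E$ after $t_0$. For $t\in[t_0,t_1)$, let $\pi$ be the probability measure on frequencies that is proportional to $|\hat\theta(t,\xi)|^2$. Put
\[
q_K=\frac{E_K}E=\int\chi(\xi/K)\,\pi(d\xi),\qquad \Gamma_K=\frac{q_K\D-\D_K}E.
\]
Note that $q_K$ is nondecreasing in $K$ and tends to $1$. We have
\[
\Gamma_K=\frac12\iint\big(|\xi|^\alpha-|\eta|^\alpha\big)\big(\chi(\eta/K)-\chi(\xi/K)\big)\,\pi(d\xi)\pi(d\eta),
\]
and the integrand is nonnegative. Keep only the region $|\eta|\leq K/2$, $|\xi|\geq K$ and its mirror image. With $c_\alpha=1-2^{-\alpha}$, this gives
\[
\Gamma_K\geq c_\alpha K^\alpha q_{K/4}(1-q_K).
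\]
Since $\D_K\leq(2K)^\alpha E_K$, we also have $K^{-\alpha}q_K\D/E\leq\Gamma_K+4$ for $K\geq1$. Lemma \ref{flux} now yields
\begin{equation}\label{q}
q_K'=2\Gamma_K+\frac{\Pi_K-q_K\Pi}E\geq\Gamma_K-M(K)\geq c_\alpha K^\alpha q_{K/4}(1-q_K)-M(K),
\end{equation}
where $M(K)=C\Omega(K^\nu)$ is nondecreasing.

Call $K\in\{4,4^2,\dots\}$ \emph{good} if $M(K)<c_\alpha K^\alpha/8$. By \eqref{osg}, $\sum_j1/M(4^j)=\infty$. The powers that are not good contribute a finite amount to this sum. Hence the sum over the good powers diverges.

Let $K$ be good and suppose that $q_{K/4}(s)\geq1/2$. By \eqref{q} at scale $K/4$, we have $q_{K/4}\geq1/4$ on
\[
I=\big[s,s+1/(4M(K))\big]\cap[t_0,t_1).
\]
By \eqref{q} at scale $K$, it follows that $q_K'>0$ almost everywhere on the part of $I$ where $q_K\leq1/2$. As $q_K(s)\geq1/2$, we get $q_K\geq1/2$ on all of $I$.

Choose a good $K_1$ with $q_{K_1/4}(t_0)\geq1/2$, and let $K_2<K_3<\cdots$ be the good powers that follow it. Since $K_{j+1}/4\geq K_j$, induction gives
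\begin{equation}\label{half}
q_{K_j}(t)\geq\frac12\quad\text{for all }t\in[t_0,t_1)\text{ with }t-t_0\leq\sum_{i=1}^j\frac1{4M(K_i)}.
\end{equation}
Thus there is a single $K$ with $E\leq2E_K$ on $[t_0,t_1)$. On this interval \eqref{EK} gives
\begin{equation}\label{lower}
E_K'\geq-C\big(K^\alpha+\Omega(K)\big)E_K.
\end{equation}
So $E_K(t_1)>0$, which contradicts $E(t_1)=0$.

\subsection{To prove Theorem \ref{th1} (ii)}
Take $\omega(r)=r$ and $t_0=0$. A bounded Lipschitz drift belongs to every $\C^\beta$, so the preceding argument applies and $E$ never vanishes. Now $M$ is constant, and all large powers of $4$ are good. Given $t$, \eqref{half} provides $K\leq Ce^{Ct}$ with $q_K\geq1/2$ on $[0,t]$. Then \eqref{lower} gives
\[
E(t)\geq E_K(t)\geq\tfrac12E(0)\exp(-CtK^\alpha),
\]
which is the assertion. \qed

\section{Proof of Theorem \ref{th2}}\label{sec4}
Constants solve \eqref{FP} when $\dv b=0$. We may therefore assume that $\theta_0$ is nonzero with mean zero. Fix $l\in\N$, with $l=1$ in parts (i) and (ii), and let $A$ be as in Lemma \ref{flat}.

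Call $p=(p_1,p_2,0,\dots,0)\in\Z^d$ \emph{admissible} if it is primitive and
\[
K(p):=\max\{|p_1|,|p_2|\}\leq2\min\{|p_1|,|p_2|\}.
\]
Write $|p|_1=|p_1|+|p_2|$. A \emph{$p$-wave} is a real mean-zero function of $p\cdot x$ whose component with frequencies $\pm p$ is nonzero and has $L^2$ norm at least that of the remainder. A mean-zero function of $p\cdot x$ within distance $1/4$ of $\cos(p\cdot x+\phi)$ is a $p$-wave, and so is any nonzero multiple of it.

\begin{lemma}\label{step}
There is $C_4=C_4(d,\alpha,l)$ with the following property. Let $p$ be admissible with $K=K(p)$ sufficiently large, and let $k,\mu,\tau,R$ be as in \eqref{par}. Every $p$-wave can be steered to a $p'$-wave, in a time between $\tau$ and $2\tau$, so that:

(a) $p'$ is admissible, $K(p')\geq K$, and $R/2\leq|p'|_1-|p|_1\leq R$;

(b) the $L^2$ norm is multiplied by at most $\exp(-K^{\alpha/4})$;

(c) the drift is divergence-free, $\|b(t)\|_{\C^j}\leq C_4\mu k^{j-1}$ for $0\leq j\leq l$, and
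\[
|b(t,x)-b(t,y)|\leq C_4\mu\min\{|x-y|,1/k\}.
\]
\end{lemma}

\begin{proof}
By symmetry, let $p=(K,n,0,\dots,0)$ with $K/2\leq n\leq K$. Suppose that $K$ has $r$ distinct prime factors, so that $2^r=K^{o(1)}$. By inclusion--exclusion, the interval $[n+R/2,n+R]$ contains at least $2^{-r}R/2-2^r$ integers coprime to $K$. This number is positive by \eqref{sizes}. Let $n'$ be one of them, and put $p'=(K,-n',0,\dots,0)$. For large $K$ we have $n'\leq\sqrt3K$. Thus (a) holds and $|p'|\leq2K$.

Normalize the state to be $\cos(p\cdot x+\phi)$ plus higher harmonics of norm at most $1$. Apply the shear given by Theorem \ref{transfer}, with $A+1$ in place of $A$. It preserves the frequencies in $x_1$, and those of the higher harmonics are at least $2K$ in modulus. At time $\tau$, the norm of their contribution is therefore at most
\[
e^{-(2K)^\alpha\tau}\leq e^{-\sigma(n')\tau}=K^{-H}c_*.
\]
Hence $\|\theta(\tau)/c_*-\cos(p'\cdot x+\phi)\|\leq2K^{-A-1}\leq K^{-A}$.

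Lemma \ref{flat} now produces a $p'$-wave of norm at most $c_*$, in an additional time of at most $4K^{-3}\leq\tau$. Since $c_*\leq K^He^{-K^\alpha\tau}$ and $K^\alpha\tau=K^{\alpha/2+o(1)}$, we obtain (b). Part (c) follows from \eqref{Vbound}, from the bound $1/K\leq\mu/k$ for the drift of Lemma \ref{flat}, and from the mean value theorem.
\end{proof}

\subsection{To prove Theorem \ref{th2} (i) and (ii)}
For large real $K$, put
\[
k(K)=\lfloor K^\gamma\rfloor,\qquad \mu(K)=\min\big\{(\log K)^2,\ \Omega(k(K))/C_4\big\}.
\]
Since $\omega$ is not Osgood, $\Omega$ is unbounded. So $\mu$ is nondecreasing and eventually at least $1$. From $\Omega(k(K))\geq\Omega(K^\gamma)/2$ and \eqref{osg}, we get
\begin{equation}\label{finite}
\int^\infty\frac{dK}{K\mu(K)}<\infty.
\end{equation}

Start from a $p^0$-wave, where $p^0=(K_0,K_0-1,0,\dots,0)$ and $K_0$ is a large integer. Apply Lemma \ref{step} repeatedly with these choices of $k$ and $\mu$. This gives admissible vectors $p^i$. Write $K_i=K(p^i)$ and $s_i=|p^i|_1$, and let $\tau_i$ be the corresponding value of $\tau$. By (a),
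\[
K_i\leq s_i<s_{i+1}\leq3K_i,\qquad s_{i+1}-s_i\geq K_i\mu(K_i)\tau_i/2.
\]
Therefore the total duration $T_*$ satisfies
\[
T_*\leq\sum_i2\tau_i\leq4\sum_i\frac{s_{i+1}-s_i}{K_i\mu(K_i)}\leq12\int_{K_0}^\infty\frac{ds}{s\,\mu(s/3)}.
\]
By \eqref{finite}, $T_*\leq T/2$ once $K_0$ is large enough.

By (c) and \eqref{mod}, the drift is bounded and $[b]_\omega\leq1$. Its $\C^\beta$ seminorm during step $i$ is at most $C_4(\log K_i)^2k(K_i)^{\beta-1}$, which is bounded in $i$ for each $\beta<1$. So \eqref{class} holds. By (b) and the energy identity, $\|\theta(t)\|\to0$ as $t\uparrow T_*$, and $\int_0^{T_*}\D\,dt<\infty$. Extending $b$ and $\theta$ by zero to $[T_*,T]$ gives a solution with $\theta(T)=0$. Since $\cos(p^0\cdot x)$ is a $p^0$-wave, this proves (ii).

For a general $\theta_0$, increase $K_0$ if necessary. Lemma \ref{start} with $T_0=T/4$, followed by Lemma \ref{flat}, steers $\theta_0$ to a $p^0$-wave within time $T/2$. The drifts used for this are bounded and Lipschitz, so they belong to the class \eqref{class}. The construction above then completes the proof of (i).

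\subsection{To prove Theorem \ref{th2} (iii)}
Reach a $p^0$-wave as before, and iterate Lemma \ref{step} with $k=\mu=1$. By (c), the drift is bounded in $\C^l$ uniformly in time. Let $t_i$ be the starting time of step $i$. Then
\[
\tau_i\leq t_{i+1}-t_i\leq2\tau_i\leq2,\qquad 1+\tau_i/4\leq s_{i+1}/s_i\leq1+\tau_i.
\]
The integers $s_i$ are strictly increasing, so $\sum_i\tau_i=\infty$ and $t_i\to\infty$. Also $\log(s_{i+1}/s_i)\geq\tau_i/8$, which gives $s_i\geq e^{(t_i-t_0)/16}$. For $t\in[t_{i+1},t_{i+2}]$ we therefore have $K_i\geq s_i/2\geq ce^{t/16}$. By (b),
\[
\|\theta(t)\|\leq\|\theta_0\|\exp(-K_i^{\alpha/4})\leq\|\theta_0\|\exp(-ce^{\alpha t/64}),
\]
and (iii) follows. \qed

\subsection{To prove Corollary \ref{cor}}
Let $b\in L^\infty([0,T];\C^\beta)$ with $\beta>1-\alpha/2$. We claim that $X_t$ has a density $\theta(t)$ for $t>0$, and that $\theta$ is a solution of \eqref{FP} on $[s,T]$ for every $s>0$.

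Mollify the initial law, and mollify $b$ in space. The resulting densities solve \eqref{FP}, have mass one, and satisfy \eqref{energy} with a uniform constant. Nash's inequality
\[
E^{1+\alpha/d}\leq C(\D+E)\|\theta\|_{L^1}^{2\alpha/d}
\]
then gives $E(t)\leq Ct^{-d/\alpha}$. By \eqref{energy}, $\int_s^T\D\,dt$ is also uniformly bounded. The mollified drifts converge uniformly. By tightness and uniqueness in law, the approximating processes converge in law to $X$. Passing to weak limits proves the claim.

If two initial laws lead to the same law of $X_T$, then Theorem \ref{th1} (i) shows that the two densities agree at every time $s>0$. Letting $s\downarrow0$ proves (i). For (ii), use the zero drift on $[0,T/2]$. Then apply Theorem \ref{th2} (i) on $[T/2,T]$ to the density of $X_{T/2}$. \qed

\section{Conclusions}
For incompressible drifts on $\T^d$, $d\geq2$, the Osgood condition is necessary and sufficient for backward uniqueness of \eqref{FP}, for every $\alpha\in(0,2)$. Stable noise lowers the regularity needed for forward uniqueness. For backward uniqueness, in contrast, the threshold does not depend on $\alpha<2$, and it drops to mere boundedness only at $\alpha=2$. Beyond the Osgood class, every datum can be brought exactly to equilibrium in any given time. For drifts bounded in $\C^l$, the fastest possible decay is double exponential.

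Three questions are not settled here. Our drift depends on the datum, and we do not know whether a single H\"older drift can make all data constant at the same time. The counterexamples are periodic, so they leave open the sharpness of Theorem \ref{th1} for square integrable solutions on $\R^d$. Finally, they use shears, and so they do not cover compressible drifts in dimension one.

\end{document}
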